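\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{rem}[dfn]{Remark}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{ex}[dfn]{Example}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\Spec}{\mathrm{Spec}\,}
\begin{document}
\title[AUTOMORPHISMS WITHOUT PERIODIC SUBVARIETIES]{AUTOMORPHISMS OF HYPERK\"AHLER MANIFOLDS WHOSE INFINITE ORBITS ARE ALL ZARISKI DENSE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
In every dimension $2n\geq4$, we construct hyperK\"ahler manifolds of Picard number two over number fields with an automorphism of positive entropy whose only proper periodic subvarieties are points. So every orbit is finite or Zariski dense. Our manifolds are lifts to characteristic zero of Hilbert schemes of points on K3 surfaces in characteristic $p$. In dimensions six and twelve, they include moduli spaces on which Ouchi obtained automorphisms from derived automorphisms of K3 surfaces.
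\end{abstract}
\maketitle

\section{INTRODUCTION}
\subsection{Motivation and Results}
Automorphisms of K3 surfaces of positive entropy have been a basic object of complex dynamics since the work of Cantat \cite{C} and McMullen \cite{Mc}. Such an automorphism $f$ of $S$ acts on the Hilbert scheme $S^{[n]}$, but this gives little new dynamics. One can fix some of the $n$ points at periodic points, or tie two of them by a relation $y=f^m(x)$, and so $S^{[n]}$ is full of periodic subvarieties. HyperK\"ahler manifolds of Picard number two with automorphisms of positive entropy were found by Oguiso \cite{O2} and by Amerik and Verbitsky \cite{AVe}. Ouchi \cite{Ou} obtained explicit ones from derived categories of K3 surfaces. We ask whether such systems can be free of all lower dimensional pieces.

\begin{dfn}
An automorphism $f$ of a projective variety $X$ is called simple if there is no $f$-periodic subvariety $Z$ with $0<\dim Z<\dim X$.
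\end{dfn}

We cannot exclude periodic points too, since the automorphisms considered here have infinitely many. Simplicity means that the orbit of \emph{every} non-periodic point is Zariski dense. For comparison, an automorphism of positive entropy of a hyperK\"ahler manifold preserves no fibration \cite{LB}, and the orbit of a very general complex point is dense \cite{AC}, \cite{O1}. These results allow countably many periodic subvarieties, which could contain all algebraic points. Over $\Qb$, the existence of one dense orbit is already an instance of the Zariski dense orbit conjecture \cite{ABR}, \cite{MeS}, \cite{Xi}. For earlier uses of dynamics to produce dense rational points on hyperK\"ahler manifolds, see \cite{AVo}, \cite{AL}.

Two earlier theorems are close to ours. Fakhruddin \cite{Fa} proved that a generic endomorphism of $\mathbb{P}^N$ has no periodic subvarieties of intermediate dimension. Verbitsky \cite{Ve} proved that a generic, hence non-algebraic, deformation of $S^{[n]}$ has no subvarieties of intermediate dimension. We prove a dynamical counterpart of Verbitsky's theorem for projective manifolds over number fields.

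Let $f$ be an automorphism of a projective K3 surface $S$ of entropy $\log\lambda>0$. There are non-zero nef real classes $\theta^\pm$ with $f^*\theta^\pm=\lambda^{\pm1}\theta^\pm$. Put $\theta:=\theta^++\theta^-$. Let $N\subset\NS(S)$ be the smallest primitive sublattice whose real span contains $\theta^+$ and $\theta^-$.

\begin{dfn}\label{adm}
The pair $(S,f)$ is called admissible if the following hold.
\begin{itemize}
\item[(A)] The class $\theta$ is ample. Equivalently, $f$ has no periodic curves.
\item[(B)] Every automorphism of $S$ commuting with a positive power of $f$ acts trivially on $N^\perp\subset H^2(S,\ZZ)$.
\end{itemize}
\end{dfn}

By (B) and the local Torelli theorem, $f$ extends to all small deformations of $S^{[n]}$ on which $N$ stays algebraic. These form a family of dimension $21-\rk N$, in which the Hilbert schemes form a divisor. We call its members, and those of the algebraic family containing it, $N$-polarized deformations.

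\begin{thm}\label{main}
Let $(S,f)$ be an admissible pair over $\Qb$ and let $n\geq2$. Then $(S^{[n]},f)$ has $N$-polarized deformations $(X,f)$ defined over number fields such that $\NS(X_{\Qb})=N$ and $f$ is simple. They are Zariski dense in the moduli space. The automorphism of a very general complex $N$-polarized deformation is simple too.
\end{thm}

The entropy of $(X,f)$ is $n\log\lambda$ by \cite{O1}. Admissible pairs with $\rk N=2$ exist (Example \ref{lattices}). So we obtain the following.

\begin{cor}\label{orbits}
For every $n\geq2$, there is a hyperK\"ahler manifold $X$ of dimension $2n$ and Picard number two over a number field $F$, with an automorphism $f$ of positive entropy, such that the following hold.
\begin{itemize}
\item[(1)] Every infinite orbit is Zariski dense, and meets each proper subvariety in a finite set.
\item[(2)] For every field $F'\supset F$, the set $X(F')$ is finite or Zariski dense.
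\end{itemize}
\end{cor}

Simplicity also determines all algebraic relations between several orbits.

\begin{thm}\label{products}
Let $(X,f)$ be as in Theorem \ref{main}, and let $f$ act diagonally on $X^m$. Every periodic subvariety of $X^m$ is defined by equations of the forms $x_j=y$ and $x_j=g(x_i)$. Here, $y$ is a periodic point and $g$ is an automorphism commuting with a positive power of $f$.
\end{thm}

This is an analogue of the theorem of Medvedev and Scanlon \cite{MeS} on polynomials in one variable.

\subsection{From derived categories}
Let $S'$ be a K3 surface with $\NS(S')=\ZZ h$, and let $M_\sigma(v)$ be the moduli space of stable objects with Mukai vector $v$ for a $v$-generic stability condition $\sigma$. Ouchi \cite{Ou} listed four pairs $(h^2,v)$ for which an autoequivalence of $D^b(S')$ acts on $M_\sigma(v)$ with positive entropy. Our theorem applies to two of them.

\begin{thm}\label{derived}
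Assume that $h^2=132$ and $v=(4,h,16)$, or that $h^2=2210$ and $v=(10,h,110)$. Then every automorphism of $M_\sigma(v)$ of positive entropy is simple if $S'$ is very general. The same holds for a Zariski dense set of $S'$ for which $M_\sigma(v)$ is defined over a number field.
\end{thm}

Condition (B) fails for the other two pairs, and we do not treat them. We also do not prove that every member of Picard number two is simple.

\subsection{Plan of the paper}
In Section 2, we collect preliminary results. The basic one is that periodic subvarieties have even dimension, so that no bad locus can be a divisor.

In Section 3, we prove Theorem \ref{main}, Corollary \ref{orbits} and Theorem \ref{products}. We reduce a periodic subvariety modulo $p$ into a symmetric product, and classify the possible limits. Then we compute the Beauville-Bogomolov-Fujiki form on the limit in two ways and get a contradiction. This outline follows Verbitsky \cite{Ve}. His tools from hyperK\"ahler metrics are replaced by the parity of dimensions and by a theorem of Bhatt \cite{Bh}. We also have to deal with Frobenius correspondences.

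In Section 4, we construct admissible pairs and prove Theorem \ref{derived}.

\subsection{Notation}
We fix an embedding $\Qb\subset\CC$. Subvarieties are irreducible. Subvarieties and Picard numbers are taken over an algebraically closed field. Simplicity does not depend on this field, by specialization in the Hilbert scheme. We write $f$ for all automorphisms induced by a given one. A map is called equivariant if it commutes with some positive power of $f$. We ignore Tate twists.

\section{PRELIMINARY}
\subsection{Hilbert schemes of points}
Let $\pi:S^{[n]}\to S^{(n)}$ be the Hilbert-Chow morphism of a K3 surface. Let $D$ be the determinant of the tautological bundle, whose fiber at $\xi$ is $H^0(\OO_\xi)$. It is $\pi$-ample. In characteristic zero, the Beauville-Bogomolov-Fujiki form gives an orthogonal decomposition \cite{Be}
\begin{equation}\label{BB}
H^2(S^{[n]},\ZZ)=H^2(S,\ZZ)\oplus\ZZ D,\qquad (D,D)=-(2n-2).
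\end{equation}
A class $x\in H^2(S)$ corresponds to the class on $S^{(n)}$ whose pull-back to $S^n$ is $\sum\mathrm{pr}_j^*x$.

\begin{lem}\label{power}
Let $m\geq1$ and $a=m(m+1)/2$. The rule $I\mapsto I^m$ defines a morphism $S^{[2]}\to S^{[2a]}$. The pull-back of $D$ has degree
\[ d(m):=\frac{a(2m+1)}{3}\leq a^{3/2} \]
on each exceptional line of $S^{[2]}\to S^{(2)}$.
\end{lem}
\begin{proof}
The universal subscheme of length two is a local complete intersection. So the quotient by the $m$-th power of its ideal is flat of degree $2a$. Along an exceptional line, the ideals are $(u,z^2)$ with $u,z$ linear forms in fixed local coordinates. The quotients by their $m$-th powers form an $\mathrm{SL}_2$-homogeneous bundle with basis $u^\alpha z^\beta$, where $0\leq\alpha<m$ and $0\leq\beta<2(m-\alpha)$. Its degree is
\[\sum(\beta-\alpha)=m(m+1)(2m+1)/6.\]
The inequality follows from $(2m+1)^2=8a+1\leq9a$.
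\end{proof}

\subsection{Periodic subvarieties}
In this subsection, the characteristic is arbitrary. For an automorphism $f$ of a projective variety, consider the condition
\begin{center}
$(*)$: there are real divisor classes $\theta^\pm$ and $\lambda>1$ such that\\
$f^*\theta^\pm=\lambda^{\pm1}\theta^\pm$ and $\theta^++\theta^-$ is ample.
\end{center}
It passes to self-products, to symmetric products, and to the source of a finite equivariant morphism. The next argument is the one used by Oguiso \cite{O2} for Calabi-Yau manifolds of odd dimension.

\begin{lem}\label{parity}
Under $(*)$, every periodic subvariety has even dimension. In particular, a proper periodic closed subset has codimension at least two.
\end{lem}
\begin{proof}
Let $Z$ have dimension $d$ and period $m$. Applying $f^m$ multiplies $(\theta^+)^i(\theta^-)^{d-i}\cdot Z$ by $\lambda^{m(2i-d)}$. So this number vanishes unless $d=2i$. But $(\theta^++\theta^-)^d\cdot Z>0$.
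\end{proof}

\begin{lem}\label{purity}
Let $V$ be a smooth simply connected projective variety satisfying $(*)$.
\begin{itemize}
\item[(1)] If a positive power of $f$ extends to a finite separable extension of the function field of $V$, then the extension is trivial.
\item[(2)] If $Y$ is normal and satisfies $(*)$, then every equivariant birational morphism $Y\to V$ is an isomorphism.
\end{itemize}
\end{lem}
\begin{proof}
Since $V$ is smooth, the branch locus in (1) and the exceptional locus in (2) have pure codimension one. They are periodic, so they are empty by Lemma \ref{parity}.
\end{proof}

\begin{lem}\label{factor}
Let $V_1,\dots,V_r,V'$ be smooth projective varieties of the same dimension $d$ with $H^1(\OO)=0$. Assume that each has a simple automorphism with a periodic point. Then an equivariant morphism $\varphi:\prod V_i\to V'$ is constant, or is a projection followed by a surjection $V_i\to V'$.
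\end{lem}
\begin{proof}
Let $H$ be ample on $V'$, and write $\varphi^*H=\sum\mathrm{pr}_i^*D_i$. The image of $V_i\times\{y\}$ for a periodic point $y$ is periodic, so it is a point or $V'$. Hence $D_i\equiv0$ or $D_i^d>0$. If the latter holds for two indices $i,l$, then $(D_i+D_l)^{2d}>0$ on $V_i\times V_l$. This contradicts $\dim V'=d$. So $\varphi$ contracts all fibers of one projection.
\end{proof}

\subsection{Specialization}
We use the following form of the specialization theorem for Picard numbers. See also \cite{MP}.

\begin{thm}[\cite{An}, \cite{Ek}]\label{andre}
Consider a smooth projective family over a smooth geometrically irreducible variety $V$ over a number field $F$, and an \'etale morphism $V\to\mathbb{A}^s$. Outside a thin subset of $F^s$, all fibers lying over a point of $F^s$ have the Picard number of the generic fiber. The complement of a thin subset is dense in $F^s$ for every place of $F$.
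\end{thm}

\begin{thm}[\cite{Ep}, {\cite[Lemma 2.13]{dJ}}]\label{epp}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field. Consider a flat projective $R$-scheme with geometrically integral generic fiber. After a finite extension of $R$, its normalization has reduced special fiber.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{Bh}}]\label{bhatt}
Let $B$ be an excellent local domain of residue characteristic $p$, and let $B^+$ be its absolute integral closure. Then $B^+/p$ is a Cohen-Macaulay $B/p$-module.
\end{thm}

The next lemma is a variant of the deformation property of rational singularities (compare \cite{MaS}).

\begin{lem}\label{normal}
Let $R$ be a complete discrete valuation ring of mixed characteristic with uniformizer $t$. Let $(B,\m)$ be a normal local domain of dimension three, flat and essentially of finite type over $R$, with $t\in\m$. Assume that $B/t$ is a domain, regular in codimension one, whose normalization $C$ is a direct summand of a regular finite extension. Then $B/t=C$.
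\end{lem}
\begin{proof}
By Theorem \ref{bhatt}, we have $H^1_\m(B^+/p)=0$. So $p$ acts injectively on the torsion module $H^2_\m(B^+)$, which is therefore zero. Hence any $\eta\in H^2_\m(B)$ dies in a finite extension domain $B'$.

Choose a prime of $B'$ over $tB$, and let $C'$ be the normalization of the quotient. The image of $\eta$ in $H^2_\m(B/t)=H^2_\m(C)$ dies in $H^2_\m(C')$. Finite extensions of regular rings of characteristic $p$ split \cite{Ho}, so $C\to C'$ splits. Thus this image is zero, and $H^2_\m(B)=tH^2_\m(B)$.

Since $B$ is normal of dimension three, $H^2_\m(B)$ has finite length. So it vanishes. Then $B/t$ has depth two, and is normal by Serre's criterion.
\end{proof}

\section{MAIN THEOREMS}
In this section, we fix an admissible pair $(S,f)$ over $\Qb$, an integer $n\geq2$ and an ample class $H\in N$.

\subsection{Reduction modulo $p$}
Let $\Gamma$ be the group of automorphisms of $S$ commuting with a positive power of $f$. An element of $\Gamma$ multiplies $\theta^\pm$ by $c^{\pm1}$ for some $c>0$. If $c=1$, it acts trivially on $N$ and on $N^\perp$, so it is the identity. Hence $\Gamma$ is torsion free.

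Spread out $S$, $f$ and $N$ over a number field, and take a large prime $p$. Put $\FF:=\overline{\FF}_p$, $W:=W(\FF)$ and $K:=W[1/p]$. Fix an embedding $\Qb\subset\overline K$. We get a model $S_W$ with special fiber $S_0$. Put $X_0:=S_0^{[n]}$ and $\overline X_0:=S_0^{(n)}$.

\begin{lem}\label{largep}
If $p$ is large enough, the following hold.
\begin{itemize}
\item[(1)] The class $\theta$ is ample on $S_0$, and $T_{S_0}$ is slope stable with respect to $H$.
\item[(2)] We have $R\pi_*\OO_{X_0}=\OO_{\overline X_0}$. The numbers $h^i(\OO)$ and $h^i(T)$ of $X_0$, and the rank of the cup product $H^1(T)\to\mathrm{Hom}(N,H^2(\OO))$, are those of $S^{[n]}$.
\item[(3)] Every automorphism of $S_0$ commuting with a positive power of $f$ is the reduction of an element of $\Gamma$.
\end{itemize}
\end{lem}
\begin{proof}
Statements (1) and (2) hold in characteristic zero and spread out. Let $g$ be as in (3). It multiplies $\theta^\pm$ by $c^{\pm1}$. Composing with a power of $f$, we may assume $1\leq c<\lambda$. Then $\theta\cdot g^*\theta$, and hence $H\cdot g^*H$, is bounded independently of $p$. The automorphisms satisfying this bound form an unramified scheme of finite type over the base. It is finite and \'etale after inverting finitely many primes. So $g$ lifts. The lift commutes with the same power of $f$, since specialization of automorphisms is injective.
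\end{proof}

From now on, we fix such a prime with $p>2n^4$.

For a power $q$ of $p$, the normalization of $S_0$ in $\FF(S_0)^{1/q}$ is a K3 surface. We call it the \emph{Frobenius cover of level $q$}. It has degree $q^2$ over $S_0$, and $f$ lifts to it uniquely. As an abstract scheme with an automorphism, it is isomorphic to $(S_0,f)$. So it has a stable tangent bundle, $f$ is simple on it, and no non-trivial automorphism of finite order commutes with a positive power of $f$. All points over $\FF$ are periodic, so Lemma \ref{factor} applies to Frobenius covers.

\begin{lem}\label{subsheaf}
Let $P=S_1\times\dots\times S_r$ be a product of Frobenius covers $g_i:S_i\to S_0$.
\begin{itemize}
\item[(1)] The bundle $\mathrm{pr}_i^*g_i^*T_{S_0}$ has no periodic saturated subsheaf of rank one.
\item[(2)] Every periodic saturated subsheaf of $T_P$ is a sum of some of the $\mathrm{pr}_i^*T_{S_i}$.
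\end{itemize}
\end{lem}
\begin{proof}
First, all Frobenius pull-backs of $T_{S_0}$ are stable. Indeed, let $L$ be a saturated line subsheaf of one of them with $L\cdot H\geq0$. Its second fundamental form for the canonical connection gives a map $L^{2}\to\Omega_{S_0}$, which is zero by stability. So $L$ descends by Cartier's theorem, and we get a contradiction by induction.

A periodic line bundle on $P$ is $\boxtimes L_l$ with each $L_l$ periodic, hence orthogonal to $g_l^*H$. Restricting to a general slice $S_i\times\{y\}$, we obtain (1).

The bundles $\mathrm{pr}_i^*T_{S_i}$ are stable of slope zero for $\sum g_l^*H$, and pairwise non-isomorphic. A periodic saturated subsheaf of their sum has slope zero. This gives (2).
\end{proof}

\begin{prop}\label{classify}
\begin{itemize}
\item[(1)] Let $E$ be a finite extension of $\FF(S_0^r)$ to which a positive power of $f$ extends. Then $E$ is the function field of a product of Frobenius covers of the $r$ factors.
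\item[(2)] Let $P\to S_0^n$ be a finite equivariant morphism from a normal variety. Then $P$ is a product $S_1\times\dots\times S_r$ of Frobenius covers. Each coordinate $P\to S_0$ is constant, or is a projection followed by a map $S_i\to S_0$ identifying $S_i$ with a Frobenius cover.
\end{itemize}
\end{prop}
\begin{proof}
(1) By Lemma \ref{purity}, the extension is purely inseparable. Take a maximal product of Frobenius covers $P$ with $\FF(P)\subset E$. Let $P'$ be the product with function field $\FF(P)^{1/p}$, and put $E':=E\cap\FF(P')$. The derivations over $E'$ define a periodic saturated subsheaf of $T_{P'}$. By Lemma \ref{subsheaf} and Jacobson's correspondence, $E'$ is the function field of a product of Frobenius covers. So $E'=\FF(P)$, and hence $E=\FF(P)$.

(2) Choose a maximal set of coordinates for which $P\to S_0^r$ is surjective. If we add one coordinate, the image is a proper periodic subvariety of $S_0^{r+1}$. It has dimension $2r$ by Lemma \ref{parity}. So $P\to S_0^r$ is generically finite. By (1) and Lemma \ref{purity} (2), $P$ is a product of Frobenius covers. The last statement follows from Lemma \ref{factor} and the case $r=1$ of (1).
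\end{proof}

Fix a prime $\ell\neq p$ and an embedding $\QQ_\ell\subset\CC$. Put
\[T:=N^\perp\subset H^2(S_0,\QQ_\ell).\]
This is the space of invariants of any positive power of $f$. For equivariant surjections $g,g':S_i\to S_0$, consider the bilinear form $g^*x\cdot g'^*y$ on $T$. Let $\langle g,g'\rangle$ be its trace with respect to the intersection form, divided by $\dim T$.

\begin{lem}\label{weil}
Let $g,g'$ have levels $q,q'$. Then $|\langle g,g'\rangle|\leq qq'$. If $q=q'$, then $\langle g,g'\rangle=q^2$.
\end{lem}
\begin{proof}
Assume $q\leq q'$. Then $g'=\psi g$ for an equivariant endomorphism $\psi$ of $S_0$ with $\psi^*\FF(S_0)=\FF(S_0)^{q'/q}$. We have
\[\langle g,g'\rangle=q^2\,\mathrm{tr}(\psi^*|_T)/\dim T.\]
If $q=q'$, then $\psi$ is an automorphism. It acts trivially on $T$ by Lemma \ref{largep} (3) and (B).

Otherwise, choose $m$ such that $S_0$ and $f$ are defined over the field with $Q=(q'/q)^m$ elements. Then $\psi^m$ is the $Q$-Frobenius endomorphism followed by an equivariant automorphism, which acts trivially on $T$. By the Weil conjectures, the eigenvalues of $\psi^*$ on $T$ have absolute value $q'/q$.
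\end{proof}

\subsection{Periodic subvarieties of lifts}
\begin{dfn}
Let $R$ be the valuation ring of a finite extension of $K$. A lift over $R$ consists of the following data.
\begin{itemize}
\item A smooth proper algebraic space $\X$ over $R$ with special fiber $X_0$, whose generic fiber $X$ is a hyperK\"ahler manifold.
\item A flat projective $R$-scheme $\overline\X$ with special fiber $\overline X_0$, to which the line bundles in $N$ extend.
\item A morphism $\X\to\overline\X$ extending $\pi$, which is an isomorphism on generic fibers, and compatible automorphisms extending $f$.
\end{itemize}
\end{dfn}

We will construct lifts in the next subsection. The following theorem is the heart of the paper.

\begin{thm}\label{key}
If the generic fiber $X$ of a lift has Picard number $\rk N$, then $f$ is simple on $X$.
\end{thm}
\begin{proof}
Assume that $Z\subset X$ is a periodic subvariety of dimension $2r$ with $0<r<n$. We replace $f$ by a power and $R$ by a finite extension whenever it is convenient. Let $t$ be a uniformizer of $R$. Let $\Y$ be the normalization of the closure of $Z$ in $\overline\X$. By Theorem \ref{epp}, we may assume that its special fiber $Y$ is reduced. Since $Y$ is finite over $\overline X_0$, Lemma \ref{parity} applies to its components.

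\medskip
\emph{Step 1. The structure of $Y$.}
The singular locus of $Y$ is periodic, so it has codimension at least two. A general complete intersection curve of large degree in $Y$ is therefore smooth. It is connected, because it is the specialization of a complete intersection curve in the irreducible generic fiber. Hence $Y$ is irreducible.

Let $Y^\nu$ be the normalization of $Y$. Let $P$ be the normalization of a reduced component of $Y^\nu\times_{\overline X_0}S_0^n$ dominating $Y^\nu$. Since $p>n$, we have $Y^\nu=P/G$. Here, $G\subset\mathrm{Aut}(P)$ is a subquotient of the symmetric group $\mathfrak S_n$, and it commutes with $f$. By Proposition \ref{classify},
\[P=S_1\times\dots\times S_r.\]
The order of $G$ is prime to $p$. So Lemma \ref{normal} applies to the local rings of $\Y$ at the points of codimension two of $Y$. Thus $Y=P/G$ outside a closed subset of codimension at least three.

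Write the map $P\to\overline X_0$ as
\[ y\longmapsto\sum_j a_j\,[g_j(y)],\qquad \sum_ja_j=n, \]
with distinct morphisms $g_j:P\to S_0$. Let $J_i$ be the non-empty set of indices $j$ such that $g_j$ is non-constant and factors through $S_i$. For $j\in J_i$, let $q_j$ be the level of $g_j:S_i\to S_0$.

By Lemma \ref{factor}, the group $G$ permutes the factors of $P$. An element preserving a factor acts on it with finite order, hence trivially. So $G\subset\mathfrak S_r$. A transposition $(i\,l)\in G$ identifies $S_i$ with $S_l$, and identifies the maps in $J_i$ with those in $J_l$, preserving the $a_j$. Its fixed locus is a diagonal $\Delta_{il}$ of codimension two. The other non-trivial elements have fixed loci of codimension at least four. Let $k_i-1$ be the number of $l$ with $(i\,l)\in G$. Then
\begin{equation}\label{count}
k_i\leq r<n,\qquad k_i\sum_{j\in J_i}a_j\leq n.
\end{equation}

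\medskip
\emph{Step 2. The map to the Hilbert scheme.}
The closure of the generic fiber in $\Y\times_{\overline\X}\X$ is proper and birational over $\Y$. Since $\Y$ is normal, it is an isomorphism over the generic point of $Y$. The locus where it is not an isomorphism is periodic, so it has codimension at least two in $Y$. We obtain an equivariant rational map $Y\dashrightarrow X_0$.

Let $U\subset P$ be the open set obtained by removing the preimage of this locus and the loci where two of the $g_j$ agree. Its complement has codimension at least two. Over $U$, we have a family of subschemes $\coprod\xi_j$, where $\xi_j$ has length $a_j$ and is supported at $g_j$.

If $g_j$ is constant, then so is $\xi_j$. Indeed, a power of $f$ acts trivially on the punctual Hilbert scheme at an $\FF$-point. By Lemma \ref{parity}, periodic rational functions on $P$ are constant.

If $g_j$ is not constant, we claim that the ideal of $\xi_j$ is a power of the maximal ideal. At the generic point of $P$, its initial forms of degree $m<n$ give a periodic subspace $I_m\subset\mathrm{Sym}^m(g_j^*\Omega_{S_0})$. Assume that its dimension $u$ satisfies $0<u<m+1$. Since $p>m$, its Wronskian is a non-zero binary form of degree $u(m+1-u)>0$. The zeros give a periodic line in the pull-back of $T_{S_0}$ over a finite extension of $\FF(P)$. This contradicts Proposition \ref{classify} (1) and Lemma \ref{subsheaf} (1). So each $I_m$ is zero or everything, and the claim follows. Write $m_j$ for the exponent, so that $a_j=m_j(m_j+1)/2$.

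Since $K_{S_0}$ is trivial, the pull-back of $D$ to $U$ is trivial. A trivialization is unique up to a constant, so its $|G|$-th power is $G$-invariant.

Near a general point of $\Delta_{il}$, the only collisions are those of $g_j(y_i)$ with $g_j(y_l)$ for $j\in J_i$. The map $g_j(y_i)+g_j(y_l)$ extends to a morphism from the blow-up of $\Delta_{il}$ to $S_0^{[2]}$. It has degree $q_j$ on the exceptional lines. By Lemma \ref{power}, our map to $X_0$ extends to this blow-up near such a point. The divisor of the trivialization of $D$ is then $-d_i$ times the exceptional divisor, where
\begin{equation}\label{di}
d_i:=\sum_{j\in J_i}q_j\,d(m_j)\leq\sum_{j\in J_i}q_j\,a_j^{3/2}.
\end{equation}

\medskip
\emph{Step 3. Restriction to a surface.}
Take $2r-2$ general sections of a large multiple $\mu H$ on $Y$, and lift them to $\Y$. They cut out a flat family of surfaces $\Sigma\subset\Y$. Its special fiber $\Sigma_0$ avoids any given subset of codimension three. It is normal, and it is smooth where $Y$ is smooth. Let $\widetilde\Sigma_0$ be its preimage in $P$.

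Let $A\subset\Sigma_0$ be the finite set of points outside the image of $U$. Let $A'\subset A$ consist of the points in the image of some $\Delta_{il}$. At the points outside $A'$, the scheme $\Sigma$ is smooth over $R$.

Let $\Sigma'$ be the closure of the generic fiber in $\Sigma\times_{\overline\X}\X$. It is isomorphic to $\Sigma$ outside $A$. The cycle of its special fiber is
\[ [\Sigma'_0]=[\Sigma^s]+\sum_{w\in A}E_w. \]
Here, $\Sigma^s$ is the strict transform of $\Sigma_0$, and $E_w$ is an effective $2$-cycle contained in a fiber of $\pi$. By Step 2, the restriction of $D$ to $\Sigma^s$ is $\sum_{w\in A}D_w$, where $D_w$ is a $\QQ$-Cartier divisor supported over $w$.

Define a bilinear form on $H^2(X_0,\QQ_\ell)$ by
\[ b(x,y):=x\cdot y\cdot[\Sigma'_0]. \]
Classes $x,y\in T$ come from $\overline X_0$. So we have
\begin{equation}\label{mixed}
b(x,y)=x\cdot y\cdot\Sigma_0,\qquad b(x,D)=0.
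\end{equation}
We also have $b(D,D)=\sum_{w\in A}(D_w^2+D^2\cdot E_w)$.

We claim that the term of $w$ vanishes if $w\notin A'$. Let $B$ be the completed local ring of $\Sigma$ at $w$. It is regular of dimension three. Over the completed local ring of $\overline\X$ at the image of $w$, the bundle $D$ extends from the special fiber of $\X$ to $\X$. This follows from $R^2\pi_*\OO_{X_0}=0$ and Grothendieck's existence theorem. So $D$ extends to $\Sigma'\times_\Sigma\Spec B$.

The punctured spectrum of $B$ has trivial Picard group. Hence this extension is $\OO(F)$ for a Cartier divisor $F$ supported over $w$. Units on the punctured spectrum of $B/t$ extend, so $F|_{\Sigma^s}=D_w$. The support of $F$ is proper over $\FF$. By the commutativity of intersections of divisors \cite[\S2.4, \S20.1]{Fu}, we obtain
\[ D_w^2+D^2\cdot E_w=F\cdot F\cdot\mathrm{div}(t)=0. \]

For $w\in A'$, we have $D^2\cdot E_w\geq0$ because $D$ is $\pi$-ample. Computing $D_w^2$ on the blow-up in Step 2, we conclude that
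\begin{equation}\label{lower}
b(D,D)\geq\sum_{w\in A'}D_w^2=-\frac1{|G|}\sum_{(i\,l)\in G}d_i^2\,(\Delta_{il}\cdot\widetilde\Sigma_0).
\end{equation}

\medskip
\emph{Step 4. Hodge theory on the generic fiber.}
Choose an isomorphism $\overline K\simeq\CC$. Both $X$ and $S^{[n]}$ specialize to $X_0$. So smooth proper base change identifies their $\ell$-adic cohomology rings. By the Fujiki relation, their Beauville-Bogomolov-Fujiki forms are proportional. The ratio is rational, as we see on $H$, and we normalize it to be one.

Since $X$ has Picard number $\rk N$, its transcendental Hodge structure is $T(X)=N^\perp$. By (\ref{BB}),
\[ T(X)\otimes\QQ_\ell=T\oplus\QQ_\ell D. \]
The form $b$ is integration over the generic fiber of $\Sigma$. So $b(x,y)=(ex,y)$ on $T(X)$ for a rational Hodge endomorphism $e$. By (\ref{mixed}), $D$ is an eigenvector of $e$ with the rational eigenvalue $c=b(D,D)/(D,D)$. The Hodge endomorphisms of $T(X)_\QQ$ form a field \cite{Za}. Hence $e=c$, that is,
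\begin{equation}\label{hodge}
b(D,D)=-(2n-2)c,\qquad b(x,y)=c\,(x,y)\quad(x,y\in T).
\end{equation}

\medskip
\emph{Step 5. The contradiction.}
For $x\in H^2(S_0,\QQ_\ell)$, the pull-back to $P$ of the corresponding class on $\overline X_0$ is $\sum_ix_i$, where
\[x_i:=\sum_{j\in J_i}a_jg_j^*x\in H^2(S_i,\QQ_\ell).\]
Put $h_i:=H_i^2>0$ and
\[ C:=\frac{\mu^{2r-2}(2r-2)!}{|G|}\prod_{i=1}^r\frac{h_i}2. \]
The class of $\widetilde\Sigma_0$ is $(\mu\sum H_i)^{2r-2}$. If $x\in T$, then $x_i\cdot H_i=0$, since $x_i$ is $f$-invariant and $H_i$ lies in the image of $f^*-1$. Expanding, we obtain
\[ b(x,y)=C\sum_i\frac{2\,x_i\cdot y_i}{h_i}\quad(x,y\in T),\qquad
\frac{\Delta_{il}\cdot\widetilde\Sigma_0}{|G|}=\frac{8C}{h_i}. \]
For the second formula, note that $H_i+H_l$ restricts to $2H_i$ on the diagonal. Taking the trace in (\ref{hodge}) gives
\[ c=2C\sum_i\frac{\alpha_i}{h_i},\qquad
\alpha_i:=\mathrm{Re}\sum_{j,j'\in J_i}a_ja_{j'}\langle g_j,g_{j'}\rangle. \]
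The right hand side of (\ref{lower}) is $-4C\sum_i(k_i-1)d_i^2/h_i$. So (\ref{lower}) and (\ref{hodge}) imply
\begin{equation}\label{final}
\sum_{i=1}^r\frac{(n-1)\alpha_i-(k_i-1)d_i^2}{h_i}\leq0.
\end{equation}

We show that every numerator is positive. Fix $i$. Let $q$ be the largest level in $J_i$, and let $a$ be the sum of the $a_j$ with $j\in J_i$ and $q_j=q$. The other levels are at most $q/p$. By Lemma \ref{weil} and (\ref{di}),
\[ \alpha_i\geq q^2\Bigl(a^2-\frac{n^2}p\Bigr),\qquad d_i^2\leq q^2\Bigl(a^3+\frac{n^3}p\Bigr). \]
Therefore
\[ \frac{(n-1)\alpha_i-(k_i-1)d_i^2}{q^2}\geq a^2\bigl((n-k_ia)+(a-1)\bigr)-\frac{2n^4}p. \]
By (\ref{count}), the integers $n-k_ia$ and $a-1$ are non-negative and not both zero. Since $p>2n^4$, the right hand side is positive. This contradicts (\ref{final}).
\end{proof}

\begin{rem}
Some condition like (B) is necessary. Let $\iota$ be a fixed point free involution of $S$ commuting with $f$ and acting by $-1$ on $N^\perp$. The pairs $\{x,\iota(x)\}$ form an invariant Lagrangian Enriques surface in $S^{[2]}$. The rational classes orthogonal to $N$ restrict to zero on it. By Voisin's theorem \cite{Vo}, it survives in all small $N$-polarized deformations.
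\end{rem}

\subsection{Construction of lifts}
In this subsection, we prove Theorem \ref{main}. Put $s:=21-\rk N$.

\begin{prop}\label{family}
The universal formal deformation $\mathfrak X$ of $X_0$ with the line bundles in $N$ has base ring $\Lambda=W[[t_1,\dots,t_s]]$. There is a flat projective $\Lambda$-scheme $\overline\X_\Lambda$ with special fiber $\overline X_0$ such that the following hold.
\begin{itemize}
\item[(1)] The morphism $\pi$ extends to a morphism from $\mathfrak X$ to the completion of $\overline\X_\Lambda$. The automorphism $f$ and the line bundles in $N$ extend compatibly to both.
\item[(2)] Over a dense open set $O\subset\Spec\Lambda[1/p]$, the fibers of $\overline\X_\Lambda$ are $N$-polarized deformations of $S^{[n]}$, and the Kodaira-Spencer map is injective.
\item[(3)] Every local $W$-homomorphism $\Lambda\to R$ whose generic point lies in $O$ gives a lift over $R$.
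\end{itemize}
\end{prop}
\begin{proof}
By Lemma \ref{largep} (2), the deformation functor is pro-represented by a quotient $\Lambda$ of $W[[t_1,\dots,t_s]]$. We may assume that $S_W^{[n]}$ is given by $t_1=\dots=t_s=0$. In characteristic zero, the universal ring of $(S_K^{[n]},N)$ is $\Lambda_K=K[[u_1,\dots,u_s]]$ by \cite{Be}.

Each truncation of the family over $\Lambda_K$ becomes integral in the coordinates $u_i/p^M$ for large $M$. By universality, we get a homomorphism $\Lambda\to\Lambda_K$. The induced map $K[[t_1,\dots,t_s]]\to\Lambda_K$ is surjective on cotangent spaces, hence an isomorphism. So $\Lambda=W[[t_1,\dots,t_s]]$, and it embeds in $\Lambda_K$.

(1) By (B) and the local Torelli theorem, $f$ acts trivially on $\Lambda_K$. So it acts trivially on $\Lambda$ and extends to $\mathfrak X$. Since $R\pi_*\OO_{X_0}=\OO_{\overline X_0}$, the sheaf $\pi_*\OO_{\mathfrak X}$ defines a flat formal deformation of $\overline X_0$, compatibly with base change. The automorphism and the line bundles in $N$ descend to it. The class $H$ is ample on $\overline X_0$, so all these data are algebraic.

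(2) We check this after base change to $\Lambda_K$. There, our family is the formal completion of the contraction of the $N$-polarized Kuranishi family of $S^{[n]}$. A contracted curve has degree zero on $N$. So nothing is contracted on a very general fiber, whose Picard lattice is $N$.

(3) Over $R$, the formal morphism in (1) gives a proper morphism between smooth connected rigid generic fibers with trivial canonical bundles. It is an isomorphism over the tube of the smooth locus of $\overline X_0$. Its Jacobian is thus a non-zero constant. So it is \'etale of degree one, hence an isomorphism. The formal morphism is therefore a formal modification. By Artin's theorem on the existence of dilatations \cite[Theorem 3.2]{Ar}, it is the completion of a unique proper morphism of algebraic spaces $\X\to\overline\X$ which is an isomorphism on generic fibers. The space $\X$ is smooth over $R$, and $f$ acts on it by uniqueness.
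\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The $N$-polarized deformations on which $H$ is ample have a smooth Deligne-Mumford moduli stack of dimension $s$ over $\Qb$. Choose a $W$-point of $\Lambda$ whose generic point lies in $O$. Let $V$ be an irreducible \'etale chart of the stack at the corresponding point, with an \'etale map $V\to\mathbb A^s$. After a finite extension $K'/K$, this point lifts to $V(K')$, and $V$ is defined over a number field contained in $K'$.

By Proposition \ref{family} and the $p$-adic inverse function theorem, there is a non-empty open subset of $V(K')$ all of whose fibers are generic fibers of lifts. Algebraic numbers are dense in $K'$. So, after enlarging the number field, Theorem \ref{andre} gives a Zariski dense set of algebraic points in this open subset whose fibers $X$ have Picard number $\rk N$. The automorphism of such an $X$ is defined over $\Qb$, because $H^0(T_X)=0$. It is simple by Theorem \ref{key}.

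After replacing $V$ by an \'etale cover of an open subset, $f$ acts on the whole family. A periodic subvariety of the geometric generic fiber would specialize to a periodic closed subscheme of $X$ of the same dimension. So $f$ is simple on the geometric generic fiber, and hence on a very general complex fiber.
\end{proof}

\subsection{Orbits and products}
\begin{proof}[Proof of Corollary \ref{orbits}]
Apply Theorem \ref{main} to a pair from Example \ref{lattices}, and take a number field $F$ over which $X$ and $f$ are defined. The Zariski closure of an orbit, or of $X(F')$, is $f$-invariant. Its components are periodic, so it is finite or equal to $X$.

Assume that an infinite orbit meets a subvariety in infinitely many points. By the dynamical Mordell-Lang theorem for automorphisms \cite{BGT}, the subvariety contains an infinite orbit of a power of $f$. So it is $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{products}]
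The pair $(X,f)$ satisfies $(*)$, and the fixed points of each positive power of $f$ are isolated. Since $X$ has no odd cohomology and $\lambda>1$, the Lefschetz numbers of these powers are unbounded. So there are infinitely many periodic points by \cite{SS}. They are Zariski dense by simplicity.

Let $Z\subset X^m$ be periodic. Choose a maximal set of coordinates for which $Z\to X^r$ is surjective. If we add one coordinate, the image $Z'$ is a proper subvariety of $X^r\times X$. Its fiber over a periodic point of $X^r$ is periodic, so it is finite or equal to $X$. By density of periodic points, $Z'\to X^r$ is generically finite. Hence $Z\to X^r$ is generically finite.

By Lemma \ref{purity}, the normalization of $Z$ is isomorphic to $X^r$. By Lemma \ref{factor}, each remaining coordinate is constant, or is a projection followed by an equivariant surjection $g:X\to X$. By Lemma \ref{purity} again, $g$ is an automorphism.
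\end{proof}

\section{FROM DERIVED CATEGORIES}
For the two pairs $(h^2,v)$ in Theorem \ref{derived}, the orthogonal complement of $v$ in the algebraic Mukai lattice has the Gram matrix
\[ N_{33}=\begin{pmatrix}8&-33\\-33&132\end{pmatrix}\qquad\text{or}\qquad
N_{221}=\begin{pmatrix}22&-221\\-221&2210\end{pmatrix}. \]
The bases are $(1,0,-4),(0,h,33)$ and $(1,0,-11),(0,h,221)$. The discriminant groups are cyclic of orders $3\cdot11$ and $13\cdot17$.

\begin{ex}\label{lattices}
Let $N$ be $N_{33}$ or $N_{221}$. There is a K3 surface $S$ over $\Qb$ with $\NS(S)=N$, and it has an automorphism $f$ such that $(S,f)$ is admissible.
\end{ex}
\begin{proof}
The surface exists by the surjectivity of the period map and Theorem \ref{andre}. The numbers $33$ and $221$ are not squares, so $N$ has no isotropic vectors. The equations
\[ 4x^2-33xy+66y^2=-1,\qquad 11x^2-221xy+1105y^2=-1 \]
have no solutions modulo $3$ and $13$ respectively. So $N$ has no $(-2)$-vectors, and the ample cone is the positive cone.

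The isometries of $N$ preserving both boundary rays are the powers of the unit $\varepsilon=23+4\sqrt{33}$, or $\varepsilon=(15+\sqrt{221})/2$. On the discriminant group, $\varepsilon$ acts by $23$, or by $15/2$. So it acts by $1$ on one primary part and by $-1$ on the other. Hence $\varepsilon^2$ extends by the identity on $N^\perp$. By the Torelli theorem, it comes from an automorphism $f$, which satisfies (A).

Let $g$ commute with a positive power of $f$. It acts on $N$ by a power of $\varepsilon$, and on the transcendental lattice $N^\perp$ by a root of unity $\zeta$. Then $1-\zeta^2$ annihilates the discriminant group. If $\zeta^2\neq1$, then $1-\zeta^2$ divides a prime number. This is impossible, since the order of the group has two prime factors. So $\zeta=\pm1$. Since $\varepsilon$ acts trivially on one primary part, we have $\zeta=1$. This proves (B).
\end{proof}

\begin{proof}[Proof of Theorem \ref{derived}]
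Put $v^2=2n-2$, so that $n=3$ or $n=6$. Let $\widetilde L$ be the Mukai lattice and let $M$ be its algebraic part. We have $\langle v,M\rangle\subset v^2\ZZ$, so $M=\ZZ v\oplus N$.

Since $M$ is primitive, there is $u\in\widetilde L$ with $\langle u,v\rangle=1$ and $u\perp N$. The lattice $M^\perp$ contains a hyperbolic plane with standard basis $e,e'$. We may take $u$ orthogonal to it. Then $w:=u+e-(u^2/2)e'$ is isotropic, $\langle w,v\rangle=1$ and $w\perp N$. The orthogonal complement $L$ of $v$ and $w$ is a K3 lattice containing $N$, and
\[ v^\perp=L\oplus\langle-(2n-2)\rangle. \]
The primitive embedding of $N$ in $L$ is unique up to isometry. So the pair $(v^\perp,N)$ is isomorphic to $(H^2(S^{[n]},\ZZ),N)$ for the surface $S$ of Example \ref{lattices}.

Let $X$ be an $N$-polarized deformation of $S^{[n]}$ of Picard number two. By the surjectivity of the period map, there is a K3 surface $S'$ with $\NS(S')=\ZZ h$ and a Hodge isometry
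\[H^2(X,\ZZ)\simeq v^\perp\simeq H^2(M_\sigma(v),\ZZ).\]
Since $n-1$ is prime, the Torelli theorem \cite{Ma} implies that $X$ is birational to $M_\sigma(v)$. The ample cone of $M_\sigma(v)$ is the positive cone \cite{Ou}, so they are isomorphic.

Both families have dimension $19$, and the moduli space of the surfaces $S'$ is irreducible. Finally, the automorphism group of $X$ is virtually cyclic. So every automorphism of positive entropy shares a power with $f$ or $f^{-1}$, and has the same periodic subvarieties. The statement now follows from Theorem \ref{main}.
\end{proof}

\end{document}
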